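\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\cc}{\mathsf c}
\newcommand{\clin}{\mathsf c_{\mathrm{lin}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spann}{\operatorname{span}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\norm}[1]{\lVert #1\rVert_2}
\newcommand{\fro}[1]{\lVert #1\rVert_F}
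\newcommand{\op}[1]{\lVert #1\rVert_{\mathrm{op}}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Sharp distortion in the JL lemma]
{The Sharp Distortion in the Johnson--Lindenstrauss Lemma\\ for Every Ambient and Target Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1\leq r<d<n$. We show that the least distortion with which all $n$-point subsets of $\R^d$ embed into $\R^r$ is
\[
 \exp\left(\Theta\left(
 \sqrt{\Bigl(\frac1r-\frac1d\Bigr)\log\Bigl(2+\frac nr\Bigr)}
 +\frac1r\log\Bigl(2+\frac nr\Bigr)
 \right)\right),
\]
with universal constants and no further restriction on the parameters. Linear maps achieve this bound, and arbitrary maps cannot beat it. The Larsen--Nelson conjecture, recently proved by Jain, gives the order of the optimal target dimension. Our theorem contains that statement. It also gives the order of the number of dimensions that can be removed, and of the error at which removing one first becomes possible.
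\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Dimension reduction asks how faithfully a finite set $X\subseteq\R^d$ can be represented in a Euclidean space of smaller dimension $r$. The \emph{distortion} of an injective map $f:X\to\R^r$ is the ratio of the largest to the smallest value of $\norm{f(x)-f(y)}/\norm{x-y}$ over distinct $x,y\in X$. Let $\cc(n,d,r)$ be the supremum, over $n$-point sets $X\subseteq\R^d$, of the infimal distortion of such a map. Define $\clin(n,d,r)$ in the same way, allowing only restrictions of linear maps $\R^d\to\R^r$. Since $n$ points lie in an affine subspace of dimension at most $n-1$, it is enough to consider $1\leq r<d<n$.

Johnson and Lindenstrauss \cite{JL} showed that a random linear map has distortion at most $1+\varepsilon$ once $r\gtrsim\varepsilon^{-2}\log n$. Following a lower bound of Alon \cite{Alon}, Larsen and Nelson \cite{LN} proved this optimal for most parameters. They conjectured that for all $0<\varepsilon<1/2$ the best target dimension has order
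\begin{equation}\label{eq:LN}
 \min\bigl\{d,\ \varepsilon^{-2}\log(2+\varepsilon^2n)\bigr\}.
\end{equation}
Alon and Klartag \cite{AK} completed the lower bound. Jain \cite{Jain} recently proved the upper bound, with a linear map. For small $r$, where the distortion is a power of $n$, bounds in both directions go back to Matou\v sek \cite{Mat}.

Because \eqref{eq:LN} holds only up to a constant factor, it does not determine the distortion once $r$ exceeds a small multiple of $d$. When the minimum in \eqref{eq:LN} equals $d$, it does not even say whether one dimension can be removed. Write $s=d-r$ and suppose that $s\leq d/2$ and that $\log n$ is small compared with $d$. The bounds known to us in this range are
\begin{equation}\label{eq:old}
 \frac{\sqrt s}{d}
 \lesssim \cc(n,d,d-s)-1\lesssim
 \min\left\{\sqrt{\frac{\log(2+n/d)}{d}},\
 \frac{\sqrt{s\log n}+\log n}{d}\right\}.
\end{equation}
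The lower bound is essentially that of Welch \cite{Welch}. It comes from an orthonormal basis, an example studied in detail by Bukh and Cox \cite{BC}, and it does not grow with $n$. The two upper bounds come from Jain's theorem and from a random orthogonal projection.

\medskip

We determine the order of $\log\cc(n,d,r)$ for all values of the three parameters. Put
\[
 \Phi(n,d,r)=\sqrt{\Bigl(\frac1r-\frac1d\Bigr)L}+\frac Lr,
 \qquad\text{where } L=\log\Bigl(2+\frac nr\Bigr).
\]

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that, for all integers $1\leq r<d<n$,
\[
 c\,\Phi(n,d,r)\leq\log\cc(n,d,r)\leq\log\clin(n,d,r)\leq C\,\Phi(n,d,r).
\]
\end{theorem}

\paragraph{\bf Remark.}
(i) In the range of \eqref{eq:old}, the theorem reads
\[
 \cc(n,d,d-s)-1\asymp
 \frac{\sqrt{s\log(2+n/d)}+\log(2+n/d)}{d}.
\]
Neither side of \eqref{eq:old} is therefore sharp in general. The lower bound is improved by an unbounded factor whenever $n/d\to\infty$. The upper bound is improved by an unbounded factor whenever $n=d^{1+o(1)}$ and $s=o(d)$.

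\smallskip

(ii) Both directions of \eqref{eq:LN} follow from Theorem~\ref{thm:main}; see Section~\ref{sec:dimension}. Neither is used in the proof.

\smallskip

(iii) We do not optimize constants. In particular, for $r\lesssim\log n$ the theorem gives the exponent of $n$ only up to a constant factor, and adds nothing to the classical bounds.

\subsection{Rank reduction}

As in \cite{SYZ,Jain}, we encode a linear map $U$ by the positive-semidefinite matrix $U^\T U$. The upper bound then follows from a statement about linear equations on the positive-semidefinite cone.

\begin{theorem}\label{thm:psd}
Let $A_1,\dots,A_m$ be positive-semidefinite $d\times d$ matrices of trace one, and let $1\leq s\leq d/2$ be an integer. There is a matrix $M\succeq0$ with $\rank M\leq d-s$ and
\[
 \max_{\ell\leq m}\abs{\tr(A_\ell M)-1}
 \leq C\,\frac{\sqrt{s\log(2+m/d^2)}+\log(2+m/d^2)}{d},
\]
where $C$ is a universal constant.
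\end{theorem}

\paragraph{\bf Remark.}
Jain's rank-halving theorem \cite[Theorem~1.2]{Jain} is the case in which $s=d/2$ and the $A_\ell$ have rank one. (If the second term dominates in that case, one takes $M=0$.) Note that $m$ is divided by $d^2$ inside the logarithm for every $s$, although a projection of corank $s$ has only about $sd$ degrees of freedom.

\subsection{The optimal target dimension}\label{sec:dimension}

Inverting Theorem~\ref{thm:main} gives the following refinement of \eqref{eq:LN}.

\begin{corollary}\label{cor:dimension}
There are universal constants $c,K>0$ with the following property. Let $2\leq d<n$ and $0<\varepsilon<1/2$. Let $r_*$ be the least $r$ such that every $n$-point subset of $\R^d$ embeds into $\R^r$ with distortion at most $1+\varepsilon$. Put
\[
 L_0=\log(2+n/d),\qquad L_\varepsilon=\log(2+n/d+\varepsilon^2n).
\]
If $\varepsilon\leq cL_0/d$, then $r_*=d$. If $\varepsilon\geq KL_0/d$, then
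\begin{equation}\label{eq:harmonic}
 \frac1{r_*}-\frac1d\asymp\frac{\varepsilon^2}{L_\varepsilon}.
\end{equation}
The inequality $\lesssim$ in \eqref{eq:harmonic} holds for every $\varepsilon$. The same statements hold for linear embeddings.
\end{corollary}

\paragraph{\bf Remark.}
For $KL_0/d\leq\varepsilon\leq\sqrt{L_0/d}$, formula \eqref{eq:LN} says only that $r_*\asymp d$. Formula \eqref{eq:harmonic} says that $d-r_*\asymp\varepsilon^2d^2/\log(2+n/d)$.

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
The first claim holds because $\Phi(n,d,r)\geq L_0/d$ for all $r<d$.

Write $t=1/r-1/d$, so that $L=\log(2+n/d+nt)$ and $\Phi=\sqrt{tL}+tL+L/d$. Note that $L_\varepsilon\geq L_0>1$. If $t\geq\varepsilon^2/L_\varepsilon$, then $L\geq L_\varepsilon-\log L_\varepsilon\geq L_\varepsilon/2$. At $r=r_*$, Theorem~\ref{thm:main} gives $tL\lesssim\varepsilon^2$, and hence $t\lesssim\varepsilon^2/L_\varepsilon$.

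For the converse, fix a small $\kappa\in(0,1)$, put $K=4/\kappa$, and assume $\varepsilon d\geq KL_0$. Let $r$ be the least positive integer with $t\leq\kappa\varepsilon^2/L_\varepsilon$. Then $r\geq2$. Also $L_\varepsilon\leq L_0+\varepsilon^2d\leq2(\varepsilon d)^2/K$, so $\kappa\varepsilon^2/L_\varepsilon\geq2/d^2$ and $r<d$. Since $L\leq L_\varepsilon$ and $L\leq L_0+td$, we get $\Phi\leq(3\sqrt\kappa+1/K)\varepsilon$. If $\kappa$ is small enough, Theorem~\ref{thm:main} gives $r_*\leq r$. Finally, by minimality of $r$,
\[
 \frac{\kappa\varepsilon^2}{L_\varepsilon}<\frac1{r-1}-\frac1d
 \leq4\Bigl(\frac1r-\frac1d\Bigr)\leq4\Bigl(\frac1{r_*}-\frac1d\Bigr).\qedhere
\]
\end{proof}

\subsection{Proof overview}

We keep two features of Jain's argument. One is the update $M\mapsto M^{1/2}(I+Q)M^{1/2}$. The other, which comes from Lovett and Meka \cite{LM}, is to freeze a constraint once its error becomes large. Jain obtains $Q$ from an isotropic Brownian motion, whose extreme eigenvalues reach $\pm1$ only when the constraints have moved by about $d^{-1/2}$. We instead take at most $s$ discrete steps. Each goes straight to the boundary of the cone, as in Barvinok \cite{Barvinok} and Pataki \cite{Pataki}, and moves a typical constraint by only $O(1/d)$. A hyperbolic cosine potential, as in Spencer \cite{Spencer}, makes the errors add up like those of a random walk.

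A natural direction for a step is the symmetric part of $gh^\T$, where $g,h$ are independent standard Gaussian vectors. It has eigenvalues near $\pm d/2$, and its effect on a typical constraint is $O(1)$. Its effect on the worst constraint, however, can be of order $\log m$, while we can afford only $\log(2+m/d^2)$. We show that a small correction in Frobenius norm removes all the outliers (Lemma~\ref{lem:distance}). For a matrix with independent Gaussian entries, such a statement follows from \v Sid\'ak's inequality and concentration, as in the work of Rothvoss \cite{Rothvoss}. That argument needs about $d^2$ independent variables, and we have $2d$.

We use second derivatives instead: although $gh^\T$ depends on only $2d$ variables, its mixed second derivatives span all $d\times d$ matrices. Integration by parts bounds the size of the correction by the trace of a sum of $m$ rank-one operators, one for each Lagrange multiplier. A dimension-free weak-type inequality shows that few of these operators are large.

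For the lower bound, we take nets in $O(d)$ random subspaces of dimension $k\asymp\log(2+n/d)$. The Borsuk--Ulam theorem gives the term $k/d$. For the term $\sqrt{sk}/d$, we expand the embedding in Hermite polynomials on each subspace and show that its nonlinear part is small. The linear parts combine into an operator with a kernel of dimension at least $s$. Testing against correlated Gaussian pairs adapted to this kernel gives the bound.

\subsection{Notation}

We use natural logarithms and write $[m]=\{1,\dots,m\}$. The Euclidean norm is $\norm{\cdot}$. For matrices, $\ip AB=\tr(A^\T B)$, and $\fro\cdot$ and $\op\cdot$ are the Frobenius and operator norms. Distances and projections in spaces of matrices refer to the Frobenius norm. The space of real symmetric $k\times k$ matrices is $\Sym_k$. The constants implicit in $\lesssim$, $\gtrsim$, $\asymp$, $O$ and $\Theta$ are universal. For $0<\rho\leq1$, the sphere $S^{k-1}$ has a $\rho$-net with at most $(1+2/\rho)^k$ points; we use this without comment.

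\section{The upper bound by iterated rank reduction}\label{sec:upper}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} given Theorem~\ref{thm:psd}]
We first recall the classical estimate
\begin{equation}\label{eq:gaussian}
 \log\clin(n,d,r)\lesssim1+L/r.
\end{equation}
If $G$ is a standard Gaussian $r\times d$ matrix and $u$ is a unit vector, then $\norm{Gu}^2$ has the $\chi_r^2$ distribution. Chernoff's bound gives $\Prob\{\chi_r^2\leq tr\}\leq(et)^{r/2}$ and $\Prob\{\chi_r^2\geq t\}\leq2^{r/2}e^{-t/4}$. Thus
\[
 e^{-1}n^{-4/r}r\leq\norm{Gu}^2\leq2r+8\log n
\]
with probability at least $1-2n^{-2}$. Take a union bound over the $\binom n2$ normalized differences of an $n$-point set. Since $\log n\leq L+\log r$, this proves \eqref{eq:gaussian}.

Suppose that $d\leq2r$, and put $s=d-r\leq d/2$. Then
\begin{equation}\label{eq:phi-small}
 L\asymp\log(2+n/d),\qquad \Phi(n,d,r)\asymp\frac{\sqrt{sL}+L}{d}.
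\end{equation}
Apply Theorem~\ref{thm:psd} to the matrices $uu^\T$, where $u$ ranges over the $m=\binom n2$ normalized differences. Write the result as $M=U^\T U$ with $U:\R^d\to\R^r$. As $\log(2+m/d^2)\leq2L$, there is $\eta\lesssim\Phi$ such that $\abs{\norm{Uu}^2-1}\leq\eta$ for all these $u$. If $\eta\leq1/2$, the distortion of $U$ is at most $\sqrt{(1+\eta)/(1-\eta)}\leq e^{2\eta}$. Otherwise $\Phi\gtrsim1$, and \eqref{eq:gaussian} suffices.

If $d>2r$, choose $q$ with $2^qr<d\leq2^{q+1}r$ and pass successively to the dimensions $2^qr,\dots,2r,r$. Distortion is submultiplicative under composition, so the previous case gives
\[
 \log\clin(n,d,r)\lesssim\sum_{j=0}^q\left(\sqrt{\frac L{2^jr}}+\frac L{2^jr}\right)
 \lesssim\sqrt{\frac Lr}+\frac Lr\lesssim\Phi(n,d,r).\qedhere
\]
\end{proof}

\section{Proof of the rank-reduction theorem}\label{sec:walk}

The direction of each step is supplied by the next proposition, which is proved in Section~\ref{sec:direction}. Throughout, $\delta=1/2000$.

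\begin{proposition}\label{prop:direction}
There is a universal constant $k_0$ such that the following holds for $k\geq k_0$. Let $A_1,\dots,A_m\in\Sym_k$ satisfy $\fro{A_\ell}\leq1$. Let $(p_\ell)_{\ell\leq m}$ be a probability vector, and let $\mathcal W\subseteq\Sym_k$ be a subspace of dimension at most $\delta k^2$. Then there is $H\in\Sym_k$, orthogonal to $\mathcal W$, such that
\[
 \lambda_{\max}(H)\geq\frac k4,\qquad\lambda_{\min}(H)\leq-\frac k4,
\]
and
\[
 \max_{\ell\leq m}\abs{\ip H{A_\ell}}\leq12\log\Bigl(2+\frac{27m}{\delta k^2}\Bigr),
 \qquad
 \sum_{\ell\leq m}p_\ell\,e^{\abs{\ip H{A_\ell}}/12}\leq16.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:psd} given Proposition~\ref{prop:direction}]
Set
\[
 \Lambda=\log\Bigl(2+\frac{108m}{\delta d^2}\Bigr),\qquad
 \theta=\min\Bigl\{1,\sqrt{\Lambda/s}\Bigr\},\qquad
 \beta=\frac{\theta d}{192},\qquad
 \eta=\frac{18\Lambda}\beta.
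\]
Then $\eta\asymp(\sqrt{s\Lambda}+\Lambda)/d$, which has the order of the claimed error. If $\eta>1/2$ or $d<2k_0$, that error is at least $1$ for a large enough $C$, and $M=0$ works. Assume from now on that $\eta\leq1/2$ and $d\geq2k_0$.

For a matrix $M$, write
\[
 q_\ell=\ip{A_\ell}M,\qquad\Psi(M)=\sum_{\ell\leq m}\cosh\bigl(\beta(q_\ell-1)\bigr).
\]
We start at $M=I_d$ and lower the rank at every step, stopping once it is at most $d-s$. There are thus at most $s$ steps. We maintain that after $j$ steps
\begin{equation}\label{eq:invariant}
 M\succeq0,\qquad\max_\ell\abs{q_\ell-1}\leq\eta,\qquad
 \Psi(M)\leq m(1+16\theta^2)^j.
\end{equation}
This holds for $j=0$. Suppose that it holds for some $j<s$ and that $k=\rank M>d-s\geq d/2$.

\smallskip
\paragraph{\bf Frozen constraints.}
Let $J=\{\ell:\beta\abs{q_\ell-1}\geq17\Lambda\}$. Since $\theta^2s\leq\Lambda$, we have $\Psi(M)\leq me^{16\Lambda}$, and so
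\[
 \abs J\leq2e^{-17\Lambda}\Psi(M)\leq2me^{-\Lambda}\leq\delta k^2.
\]
Regard $\widetilde A_\ell=M^{1/2}A_\ell M^{1/2}/q_\ell$ as an operator on the $k$-dimensional range of $M$. It is positive semidefinite with trace one, so $\fro{\widetilde A_\ell}\leq1$. Apply Proposition~\ref{prop:direction} to these operators, with
\[
 \mathcal W=\spann\{\widetilde A_\ell:\ell\in J\},\qquad
 p_\ell=\cosh\bigl(\beta(q_\ell-1)\bigr)/\Psi(M).
\]
Let $H$ be the result, and put $z_\ell=\abs{\ip H{\widetilde A_\ell}}/12$. Then $z_\ell=0$ for $\ell\in J$, $z_\ell\leq\Lambda$ for all $\ell$, and $\sum_\ell p_\ell e^{z_\ell}\leq16$.

\smallskip
\paragraph{\bf The step.}
Put $\lambda_+=\lambda_{\max}(H)$ and $\lambda_-=-\lambda_{\min}(H)$. Let
\[
 Q=\begin{cases}
 H/\lambda_-&\text{with probability }\lambda_-/(\lambda_++\lambda_-),\\
 -H/\lambda_+&\text{with probability }\lambda_+/(\lambda_++\lambda_-),
 \end{cases}
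\]
extended by zero on $\ker M$. Then $\E Q=0$, and $\lambda_{\min}(Q)=-1$ in both outcomes. Hence $M'=M^{1/2}(I+Q)M^{1/2}$ is positive semidefinite and has rank less than $k$.

The new values are $q_\ell'=q_\ell(1+\ip Q{\widetilde A_\ell})$. The increment $\Delta_\ell=\beta(q_\ell'-q_\ell)$ has mean zero. Since $q_\ell\leq2$ and $\lambda_\pm\geq d/8$,
\[
 \abs{\Delta_\ell}\leq\frac{16\beta}d\abs{\ip H{\widetilde A_\ell}}=\theta z_\ell\leq\Lambda.
\]
If $\ell\in J$, then $q_\ell'=q_\ell$. If $\ell\notin J$, then $\beta\abs{q_\ell'-1}\leq18\Lambda$. So $\abs{q_\ell'-1}\leq\eta$ for all $\ell$, in both outcomes.

\smallskip
\paragraph{\bf The potential.}
As $\E\Delta_\ell=0$ and $\theta\leq1$,
\[
 \E e^{\pm\Delta_\ell}\leq1+\sum_{i\geq2}\frac{(\theta z_\ell)^i}{i!}\leq1+\theta^2e^{z_\ell}.
\]
It follows that
\[
 \E\Psi(M')\leq\Psi(M)\sum_\ell p_\ell(1+\theta^2e^{z_\ell})\leq(1+16\theta^2)\Psi(M).
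\]
At least one of the two outcomes therefore satisfies \eqref{eq:invariant} with $j+1$ in place of $j$. The final matrix has the required properties.
\end{proof}

\section{Construction of the direction}\label{sec:direction}

In this section, $g,h$ are independent standard Gaussian vectors in $\R^k$, and $Z=gh^\T$. The entries of $Z$ are orthonormal in $L^2$. So for every orthogonal projection $P$ on $\R^{k\times k}$,
\begin{equation}\label{eq:isotropic}
 \E\fro{PZ}^2=\rank P.
\end{equation}
The main estimate says that $Z$ is close to any symmetric polyhedron with few facets, all far from the origin. Estimates of this kind are dual to lower bounds on widths in $L^1$; see Malykhin \cite{Malykhin} for the case of independent functions.

\begin{lemma}\label{lem:distance}
Let $A_1,\dots,A_m\in\R^{k\times k}$ satisfy $\fro{A_\ell}\leq1$, let $b>0$, and let
\[
 \mathcal K=\{H\in\R^{k\times k}:\abs{\ip H{A_\ell}}\leq b\text{ for all }\ell\leq m\}.
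\]
Then $\E\dist(Z,\mathcal K)^2\leq27\,m\,e^{-b/6}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:direction} given Lemma~\ref{lem:distance}]
The positive-semidefinite quadratic form $E\mapsto\sum_\ell p_\ell\ip E{A_\ell}^2$ on $\Sym_k$ has trace at most one. So at most $\delta k^2$ of its eigenvalues exceed $1/(\delta k^2)$. Add the corresponding eigenvectors to $\mathcal W$ to obtain a subspace $\mathcal W'$ of dimension at most $2\delta k^2$. Let $\Pi$ be the orthogonal projection of $\R^{k\times k}$ onto $\Sym_k\cap(\mathcal W')^\perp$. For every $E$ in the range of $\Pi$,
\begin{equation}\label{eq:bessel}
 \sum_\ell p_\ell\ip E{A_\ell}^2\leq\frac{\fro E^2}{\delta k^2}.
\end{equation}

Put $b=12\log(2+27m/(\delta k^2))$, and let $\mathcal K$ be the polyhedron of Lemma~\ref{lem:distance} for the matrices $\Pi A_\ell$. Let $Z'$ be the point of $\mathcal K$ nearest to $Z$, and set
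\[
 H=\Pi Z',\qquad E=H-\Pi Z.
\]
Then $H$ is symmetric and orthogonal to $\mathcal W$, and $\abs{\ip H{A_\ell}}=\abs{\ip{Z'}{\Pi A_\ell}}\leq b$. By the lemma,
\begin{equation}\label{eq:correction}
 \E\fro E^2\leq27me^{-b/6}\leq\delta k^2e^{-b/12}.
\end{equation}
We check that the remaining properties hold with positive probability.

\smallskip
\paragraph{\bf Extreme eigenvalues.}
The matrix $Z_0=(Z+Z^\T)/2$ has the eigenvalues $(\ip gh\pm\norm g\norm h)/2$. By the law of large numbers, we can choose $k_0$ so that, with probability at least $3/4$, one of them is at least $k/3$ and the other is at most $-k/3$. The difference $Z_0-\Pi Z$ is the projection of $Z$ onto $\mathcal W'$, which is orthogonal to $E$. So \eqref{eq:isotropic} and \eqref{eq:correction} give $\E\fro{H-Z_0}^2\leq3\delta k^2$, and
\[
 \Prob\{\fro{H-Z_0}\geq k/12\}\leq432\delta<1/4.
\]
Thus $H$ has the required eigenvalues with probability at least $1/2$.

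\smallskip
\paragraph{\bf The exponential moment.}
Distinguishing whether or not $\abs{\ip E{A_\ell}}\leq1$, we obtain
\[
 e^{\abs{\ip H{A_\ell}}/12}\leq e^{1/12}e^{\abs{\ip Z{\Pi A_\ell}}/12}+e^{b/12}\ip E{A_\ell}^2.
\]
If $A$ has singular values $\sigma_i$ and $\fro A\leq1$, then for $\abs t<1$,
\[
 \E e^{t\ip ZA}=\prod_i(1-t^2\sigma_i^2)^{-1/2}\leq(1-t^2)^{-1/2}.
\]
So the first term has expectation at most $3$. By \eqref{eq:bessel} and \eqref{eq:correction}, the $p$-average of the second term has expectation at most $1$. By Markov's inequality, $\sum_\ell p_\ell e^{\abs{\ip H{A_\ell}}/12}\leq16$ with probability at least $3/4$. All the properties therefore hold together with probability at least $1/4$.
\end{proof}

To prove Lemma~\ref{lem:distance}, we need some Gaussian analysis. Let $\gamma$ be the standard Gaussian measure on a Euclidean space, and let $\mathcal L=\Delta-\ip x\nabla$ be the Ornstein--Uhlenbeck operator. The resolvent $R=(I-\mathcal L)^{-1}$ is the positive self-adjoint operator on $L^2(\gamma)$ that multiplies the degree-$j$ Hermite component $f_j$ of $f$ by $1/(1+j)$. It maps $L^2(\gamma)$ into the Sobolev space $W^{2,2}(\gamma)$, and
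\begin{equation}\label{eq:L2}
 \int\fro{\nabla^2Rf}^2\,d\gamma
 =\sum_j\frac{j(j-1)}{(1+j)^2}\|f_j\|_{L^2(\gamma)}^2\leq\|f\|_{L^2(\gamma)}^2.
\end{equation}

Second-order Gaussian Riesz transforms are known to be of weak type $(1,1)$ in each fixed dimension \cite{GMST}. We need a constant that does not depend on the dimension. The proof below replaces the Calder\'on--Zygmund decomposition by an obstacle problem. This idea is not ours: Ouyang, Spector and Stockdale \cite{OSS} used it for the Euclidean vector Riesz transform.

\begin{lemma}\label{lem:weak}
For every $f\in L^2(\gamma)$ and $\lambda>0$,
\[
 \gamma\{\fro{\nabla^2Rf}>\lambda\}\leq\frac2\lambda\|f\|_{L^1(\gamma)}.
\]
\end{lemma}

\begin{proof}
The functional $\mu\mapsto\int(f-\mu)R(f-\mu)\,d\gamma$ is convex and continuous. So it attains its minimum on the weakly compact convex set $\{\mu\in L^2(\gamma):\abs\mu\leq\lambda\}$. Let $\mu$ be a minimizer, and put $w=R(f-\mu)\in W^{2,2}(\gamma)$ and $\Omega=\{w\neq0\}$. By minimality, $\int w(\mu'-\mu)\,d\gamma\leq0$ whenever $\abs{\mu'}\leq\lambda$. Taking $\mu'=\lambda\sgn w$ shows that $\mu=\lambda\sgn w$ almost everywhere on $\Omega$.

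For $\rho>0$, let $\phi(t)=t/\sqrt{t^2+\rho}$. Since $f-\mu=(I-\mathcal L)w$,
\[
 \int\phi(w)(f-\mu)\,d\gamma=\int\bigl(\phi(w)w+\phi'(w)\norm{\nabla w}^2\bigr)\,d\gamma\geq0.
\]
Letting $\rho\to0$, we obtain by dominated convergence
\begin{equation}\label{eq:omega}
 \int_\Omega\abs\mu\,d\gamma=\lambda\gamma(\Omega)\leq\int_\Omega\abs f\,d\gamma.
\end{equation}

The gradient of a Sobolev function vanishes almost everywhere on the zero set of the function \cite[Lemma~7.7]{GT}. Apply this to $w$ and then to its partial derivatives. It shows that $\nabla w$ and $\nabla^2w$ vanish almost everywhere outside $\Omega$. Hence $\mu=f$ and $\nabla^2Rf=\nabla^2R\mu$ almost everywhere outside $\Omega$. With \eqref{eq:omega}, the first identity gives $\|\mu\|_{L^1}\leq\|f\|_{L^1}$, and so $\|\mu\|_{L^2}^2\leq\lambda\|f\|_{L^1}$. The second identity, Chebyshev's inequality and \eqref{eq:L2} now give
\[
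 \gamma\{\fro{\nabla^2Rf}>\lambda\}\leq\gamma(\Omega)+\lambda^{-2}\|\mu\|_{L^2}^2\leq\frac2\lambda\|f\|_{L^1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:distance}]
The polyhedron $\mathcal K$ contains the orthogonal complement of the $A_\ell$. So \eqref{eq:isotropic} gives $\E\dist(Z,\mathcal K)^2\leq m$, which suffices if $b\leq9$. Assume $b>9$.

\smallskip
\paragraph{\bf Lagrange multipliers.}
Let $Z'$ be the point of $\mathcal K$ nearest to $Z$, and put $Y=Z-Z'$. Then $Y$ lies in the normal cone of $\mathcal K$ at $Z'$. That is,
\[
 Y=\sum_\ell y_\ell A_\ell,\qquad y_\ell\ip{Z'}{A_\ell}=b\abs{y_\ell}\quad(\ell\leq m)
\]
for some $y\in\R^m$. Choose the solution $y$ of least Euclidean norm. It is a semialgebraic, hence measurable, function of $(g,h)$. We have
\begin{equation}\label{eq:kkt}
 \ip ZY=\fro Y^2+b\sum_\ell\abs{y_\ell}.
\end{equation}
Since $0\in\mathcal K$, we have $\fro Y\leq\fro Z$. Thus $\abs{y_\ell}\leq\fro Z^2/b$, and each $y_\ell$ is in $L^2$. Put
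\[
 D^2=\E\fro Y^2,\qquad a=\sum_\ell\E\abs{y_\ell}.
\]

\paragraph{\bf A trace identity.}
We work on $\R^{2k}$ with coordinates $(g,h)$. For $f\in L^2(\gamma)$, let $\mathcal Tf$ be the $k\times k$ matrix with entries $\partial_{g_i}\partial_{h_j}Rf$. It is a block of $\nabla^2Rf$, so it obeys the bounds of \eqref{eq:L2} and Lemma~\ref{lem:weak}. Each $g_ih_j$ is a Hermite polynomial of degree two, so integration by parts gives
\[
 \E\,\mathcal Tf=\E[Z\,Rf]=\tfrac13\E[Zf].
\]
Put $B_\ell=\mathcal Ty_\ell$, and define a random linear operator $T$ on $\R^{k\times k}$ by
\[
 T(H)=\sum_\ell\ip{B_\ell}HA_\ell.
\]
By \eqref{eq:kkt},
\begin{equation}\label{eq:trace}
 \E\tr T=\sum_\ell\ip{A_\ell}{\E B_\ell}=\tfrac13\E\ip ZY=\tfrac13(D^2+ba).
\end{equation}
By linearity of $\mathcal T$, the $(i,j)$ entry of $T(H)$ is $\ip{\mathcal TY_{ij}}H$. So \eqref{eq:L2} bounds the Hilbert--Schmidt norm of $T$:
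\begin{equation}\label{eq:HS}
 \E\|T\|_{\mathrm{HS}}^2=\sum_{i,j}\E\fro{\mathcal TY_{ij}}^2\leq D^2.
\end{equation}

\paragraph{\bf Bounding the trace.}
Let $J=\{\ell:\fro{B_\ell}>1\}$, and let $P$ be the orthogonal projection onto $\spann\{A_\ell:\ell\in J\}$. Pointwise,
\[
 \tr T=\tr(PT)+\sum_{\ell\notin J}\ip{(I-P)A_\ell}{B_\ell}
 \leq\sqrt{\abs J}\,\|T\|_{\mathrm{HS}}+\sum_\ell\min\{1,\fro{B_\ell}\}.
\]
Lemma~\ref{lem:weak} gives $\sum_\ell\Prob\{\fro{B_\ell}>\lambda\}\leq2a/\lambda$. Therefore $\E\abs J\leq2a$, and for $0<\tau\leq1$,
\[
 \E\sum_\ell\min\{1,\fro{B_\ell}\}\leq m\tau+\int_\tau^1\frac{2a}\lambda\,d\lambda=m\tau+2a\log(1/\tau).
\]
Combining these bounds with \eqref{eq:trace}, \eqref{eq:HS} and the Cauchy--Schwarz inequality,
\[
 D^2+ba\leq3\sqrt{2a}\,D+3m\tau+6a\log(1/\tau)
 \leq\frac{D^2}2+3m\tau+\bigl(9+6\log(1/\tau)\bigr)a.
\]
For $\tau=e^{-(b-9)/6}$, the terms containing $a$ cancel. We are left with $D^2\leq6m\tau\leq27me^{-b/6}$.
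\end{proof}

\section{The lower bound}\label{sec:lower}

It remains to prove the first inequality of Theorem~\ref{thm:main}. Its main case is the following.

\begin{proposition}\label{prop:lower}
Let $1\leq k\leq d$. There is a set $X\subseteq\R^d$ with $\abs X\leq65\cdot5^kd$ such that, for every $1\leq s<d$, every embedding of $X$ into $\R^{d-s}$ has distortion at least $1+c(\sqrt{sk}+k)/d$. Here $c>0$ is a universal constant.
\end{proposition}

We will twice pass from distances to inner products. Suppose that $0\in X$ and that $f$ has distortion $1+\varepsilon\leq2$ on $X$. After translating and scaling $f$, we may assume that $f(0)=0$ and
\[
 0\leq\norm{f(x)-f(y)}^2-\norm{x-y}^2\leq3\varepsilon\norm{x-y}^2\qquad(x,y\in X).
\]
By polarization,
\begin{equation}\label{eq:polar}
 \abs{\ip{f(x)}{f(y)}-\ip xy}\leq6\varepsilon\max_{u\in X}\norm u^2\qquad(x,y\in X).
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main} given Proposition~\ref{prop:lower}]
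The quantity $\cc(n,d,r)$ is nondecreasing in $n$ and in $d$. Replacing $d$ by $\min\{d,2r\}$ changes $\Phi$ by a factor of at most $\sqrt2$. So we may assume that $d\leq2r$, and \eqref{eq:phi-small} applies with $s=d-r$. The following three cases cover all $n$.

Suppose that $n<325d$, so that $L\asymp1$. Take $X=\{0,e_1,\dots,e_d\}$, and let $f$ be an embedding with distortion $1+\varepsilon\leq2$, normalized as above. The Gram matrix $\Gamma$ of the vectors $f(e_i)$ has at least $s$ zero eigenvalues. By \eqref{eq:polar}, $s\leq\fro{\Gamma-I}^2\leq36\varepsilon^2d^2$. Thus $\cc(n,d,r)\geq1+\sqrt s/(6d)$, which suffices.

Suppose that $325d\leq n<36^d$. Then $k=\min\{d,\lfloor\log_5(n/(65d))\rfloor\}$ satisfies $k\geq1$ and $k\asymp L$. Since $\Phi\lesssim1$ in this range, Proposition~\ref{prop:lower} gives the claim.

Finally, suppose that $n\geq36^d$, so that $\Phi\lesssim(\log n)/d$. Here we use a classical topological argument; compare \cite{Mat}. Put $\rho=3n^{-1/d}\leq1/12$, and let $X$ be a $\rho$-net of $S^{d-1}$ with at most $n$ points. An embedding of $X$ with distortion $D$ can be scaled to be noncontracting and $D$-Lipschitz. By Kirszbraun's theorem, it extends to a $D$-Lipschitz map $S^{d-1}\to\R^r$. As $r<d$, the Borsuk--Ulam theorem gives a point $v$ such that $v$ and $-v$ have the same image. Comparing net points within $\rho$ of $v$ and of $-v$, we get $2-2\rho\leq2D\rho$. So $D\geq n^{1/d}/6\geq n^{1/(2d)}$.
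\end{proof}

The set in Proposition~\ref{prop:lower} is built from the following matrices. Fix a $1/2$-net $\mathcal N$ of $S^{k-1}$ with $\abs{\mathcal N}\leq5^k$.

\begin{lemma}\label{lem:frames}
Let $1\leq k\leq d$ and $N=64d$. There are $k\times d$ matrices $G_1,\dots,G_N$ such that
\begin{enumerate}
\item[(a)] $\op{G_i}\leq6\sqrt d$ for all $i$;
\item[(b)] the matrix $S=\frac1N\sum_iG_i^\T G_i$ satisfies $S\succeq\frac k4I$;
\item[(c)] $\frac1N\sum_i\op{G_iP}\leq6(\sqrt{\rank P}+\sqrt k)$ for every orthogonal projection $P$ on $\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two standard facts; see \cite{DS}. A $1$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ with probability at most $e^{-t^2/2}$. For a standard Gaussian $p\times q$ matrix with $p\geq q$, the largest singular value has mean at most $\sqrt p+\sqrt q$, and the smallest has mean at least $\sqrt p-\sqrt q$.

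Take the $G_i$ to be independent standard Gaussian matrices. Then (a) fails with probability at most $64de^{-8d}<1/10$. Stack the $G_i$ into an $Nk\times d$ matrix. Except with probability $e^{-9d/2}<1/10$, its least singular value is at least $\sqrt{Nk}-4\sqrt d\geq\sqrt{Nk}/2$. This gives (b).

Fix $u_1,\dots,u_N\in\mathcal N$ and $j\in[d]$. The $N\times d$ matrix $\Gamma$ with rows $u_i^\T G_i$ is standard Gaussian. The maximum of $\fro{\Gamma P}$ over orthogonal projections $P$ of rank $j$ is a $1$-Lipschitz function of $\Gamma$. Its mean is at most $\sqrt j\,\E\op\Gamma\leq2\sqrt{jN}$. So it exceeds $2\sqrt{jN}+3\sqrt{kN}$ with probability at most $e^{-9kN/2}$. The probability that this happens for some $j$ and some $(u_i)$ is at most $d\,5^{kN}e^{-9kN/2}<1/10$. Outside this event, given $P$ of rank $j$, choose $u_i\in\mathcal N$ with $\norm{PG_i^\T u_i}\geq\op{G_iP}/2$. Then
\[
 \frac1N\sum_i\op{G_iP}\leq\frac2{\sqrt N}\fro{\Gamma P}\leq4\sqrt j+6\sqrt k,
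\]
which gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take the matrices of Lemma~\ref{lem:frames}, and let
\[
 X=\{0\}\cup\{G_i^\T u:i\in[N],\ u\in\mathcal N\}.
\]
Let $f:X\to\R^{d-s}$ have distortion $1+\varepsilon$. We may assume that $\varepsilon\leq1$ and that \eqref{eq:polar} holds. Put $\eta=864\varepsilon d$. We must show that $\eta\gtrsim\sqrt{sk}+k$.

\smallskip
\paragraph{\bf Extension to the subspaces.}
The convex hull of $\mathcal N$ contains the ball of radius $1/2$. Triangulate its boundary with vertices in $\mathcal N$, and extend the barycentric coordinates by positive homogeneity. This gives a continuous map $\alpha^+:\R^k\to\R^{\mathcal N}$. Its odd part $\alpha(z)=(\alpha^+(z)-\alpha^+(-z))/2$ satisfies
\[
 \sum_{u\in\mathcal N}\alpha_u(z)u=z,\qquad\sum_{u\in\mathcal N}\abs{\alpha_u(z)}\leq2\norm z.
\]
Define odd continuous maps $f_i:\R^k\to\R^{d-s}$ by $f_i(z)=\sum_u\alpha_u(z)f(G_i^\T u)$. By \eqref{eq:polar} and (a), for all $i,j\in[N]$ and $z,z'\in\R^k$,
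\begin{equation}\label{eq:extended}
 \abs{\ip{f_i(z)}{f_j(z')}-\ip{G_i^\T z}{G_j^\T z'}}\leq\eta\norm z\norm{z'}.
\end{equation}

\paragraph{\bf The topological bound.}
The map $v\mapsto\sum_if_i(G_iv)$ from $S^{d-1}$ to $\R^{d-s}$ is odd and continuous. By the Borsuk--Ulam theorem, it vanishes at some $v$. Average \eqref{eq:extended} over $i,j$, with $z=G_iv$ and $z'=G_jv$. Together with (b), this gives
\[
 \frac k4\ip{Sv}v\leq\norm{Sv}^2\leq\eta\Bigl(\frac1N\sum_i\norm{G_iv}\Bigr)^2\leq\eta\ip{Sv}v.
\]
Hence $\eta\geq k/4$. This finishes the proof if $s\leq k$, so assume $s>k$.

\smallskip
\paragraph{\bf Linearization.}
For a standard Gaussian vector $z\in\R^k$, put
\[
 U_i=\E[f_i(z)z^\T],\qquad\nu_i(z)=f_i(z)-U_iz,\qquad E_{ij}=U_i^\T U_j-G_iG_j^\T.
\]
Each $\nu_i$ is odd and orthogonal to the linear functions, so its Hermite expansion starts in degree three or higher.

For a $k\times k$ matrix $B$ with $\op B\leq1$, let $z,z'$ be jointly Gaussian, each standard, with $\E[zz'^\T]=B$. The conditional expectation of either vector given the other is linear. So $\E\ip{\nu_i(z)}{U_jz'}$ and $\E\ip{U_iz}{\nu_j(z')}$ vanish. Taking expectations in \eqref{eq:extended} yields
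\begin{equation}\label{eq:coupling}
 \abs{\ip{E_{ij}}B+\E\ip{\nu_i(z)}{\nu_j(z')}}\leq\eta k.
\end{equation}

Write $v_i=\E\norm{\nu_i(z)}^2$, and take $j=i$. The choice $B=I$ gives $\tr E_{ii}+v_i\leq\eta k$. For $B=I/2$, the Hermite component of degree $q$ contributes to $\E\ip{\nu_i(z)}{\nu_i(z')}$ with the factor $2^{-q}$. This choice therefore gives $\frac12\tr E_{ii}+\frac18v_i\geq-\eta k$. Eliminating $\tr E_{ii}$, we find $v_i\leq4\eta k$. Now \eqref{eq:coupling}, the Cauchy--Schwarz inequality and homogeneity give
\begin{equation}\label{eq:nuclear}
 \abs{\ip{E_{ij}}B}\leq5\eta k\op B\qquad\text{for all $i,j\in[N]$ and all }B\in\R^{k\times k}.
\end{equation}

\paragraph{\bf Testing against the kernel.}
The matrix $U=\frac1N\sum_iU_iG_i$ has $d-s$ rows and $d$ columns. So there is an orthogonal projection $P$ of rank $s$ with $UP=0$. By (b) and \eqref{eq:nuclear},
\[
 \frac{sk^2}{16}\leq\fro{SP}^2-\fro{UP}^2
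 =-\frac1{N^2}\sum_{i,j}\ip{E_{ij}}{G_iPG_j^\T}
 \leq\frac{5\eta k}{N^2}\sum_{i,j}\op{G_iPG_j^\T}.
\]
Let $P_j$ be the orthogonal projection onto the range of $PG_j^\T$. Its rank is at most $k$, and
\[
 \op{G_iPG_j^\T}\leq\op{G_iP_j}\op{G_jP}.
\]
Apply (c) first to the sum over $i$ and then to the sum over $j$. As $s>k$,
\[
 \frac1{N^2}\sum_{i,j}\op{G_iPG_j^\T}\leq12\sqrt k\cdot12\sqrt s.
\]
Therefore $sk^2/16\leq720\,\eta k\sqrt{sk}$, that is, $\eta\gtrsim\sqrt{sk}$. This proves the proposition, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
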